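\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\He}{He}

\title{Tight Bounds for $\ell_p$-Subspace Embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
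\maketitle

\begin{abstract}
Let $N_p(d,\eps)$ be the least $N$ such that every $d$-dimensional subspace of any $\ell_p^n$ embeds linearly into $\ell_p^N$ with relative error $\eps$. For every constant $p\geq 1$ that is not an even integer, we show that
\[
	N_p(d,\eps)=\widetilde\Theta_p\bigl(d^{\max\{1,p/2\}}\,\eps^{-2(d-1)/(d+2p)}\bigr)
	\qquad\text{for all } d\geq 2,\ 0<\eps\leq 1/2,
\]
where the tilde hides powers of $\log(d/\eps)$. In particular, $N_p(d,\eps)\gtrsim_p d^{p/2}/(\eps^2\polylog(1/\eps))$ for $p>2$ and $d\gtrsim\log(1/\eps)$, which solves a problem left open by Li (2026). For $1\leq p<2$ and $\eps\geq 1/\poly(d)$, we remove all logarithms from Li's lower bound, so that $N_p(d,\eps)=\Theta(d/\eps^2)$. This exact order does not extend to all $d\gtrsim\log(1/\eps)$: we prove that $N_p(d,\eps)=o(d/\eps^2)$ when $d\asymp\log(1/\eps)$.
\end{abstract}

\section{Introduction}

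A basic question in the local theory of Banach spaces asks how many coordinates are needed to represent a finite-dimensional subspace of $L^p$ almost isometrically. After discretizing the measure, it becomes a question about matrices.

\begin{definition}[$\ell_p$-subspace embedding]
	$N_p(d,\eps)$ is the least $N$ with the following property. Whatever $n$ and $A\in\R^{n\times d}$ are, some $\Phi\in\R^{N\times n}$ satisfies $\norm{\Phi Ax}_p=(1\pm\eps)\norm{Ax}_p$ for all $x\in\R^d$.
\end{definition}

Throughout, $p\geq1$ is fixed, constants may depend on $p$, and $\alpha=\max\{1,p/2\}$. The classical upper bound \cite{BLM89,LT91} is
\begin{equation}\label{eqn:classical}
	N_p(d,\eps)\lesssim d^{\alpha}\eps^{-2}\log^{C}(d/\eps).
\end{equation}
Reis and Rothvoss~\cite{RR26} for $p=1$, and Dai and Kosov~\cite{DK26a} for $1<p<2$, recently improved it to
\begin{equation}\label{eqn:linear}
	N_p(d,\eps)\lesssim d/\eps^2\qquad(1\leq p<2).
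\end{equation}
For $p>2$ and fixed $\eps$, the logarithm was removed in \cite{PT26,DK26b}.

Less is known about lower bounds. The factor $d^\alpha$ is needed already for $\eps=1/2$ \cite{BDGJN77}. When $p$ is even, isometric embeddings exist and $N_p(d,\eps)$ stays bounded as $\eps\to0$, so we consider $p\notin2\Z$. For fixed $d$, the order is $\eps^{-2(d-1)/(d+2p)}$, with constants depending on $d$ \cite{LLW23,Li26a}. For $d\gtrsim\log(1/\eps)$, Li, Wang and Woodruff~\cite{LWW21} proved the lower bound $\widetilde\Omega(\eps^{-2})$, and Li~\cite{Li26} raised it to $d/(\eps^2\polylog(d/\eps))$. This leaves a polylogarithmic gap for $p<2$ and a polynomial gap for $p>2$. Whether $\widetilde\Omega(d^{p/2}/\eps^2)$ holds for $p>2$ is left open in \cite{Li26}.

As in \cite{LWW21,Li26}, we first bound the size of a data structure.

\begin{definition}[$\ell_p$-subspace sketch, for-all version]
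	A sketch of a matrix $A\in\R^{n\times d}$ with $O(\log(nd))$-bit entries is a randomized data structure $Q_p$ whose answers, with probability at least $0.9$, satisfy $Q_p(x)=(1\pm\eps)\norm{Ax}_p^p$ simultaneously for all $x\in\R^d$.
\end{definition}

Let $\Lambda=\log(1/\eps)$. For $d\geq e\Lambda$, put
\[
	\kappa(d,\eps)=1+\frac{\Lambda}{\log(d/\Lambda)},
	\qquad
	n_p(d,\eps)=
	\begin{cases}
		d\,\eps^{-2}\kappa(d,\eps)^{-p-1/2}, & 1\leq p<2,\\
		d^{p/2}\eps^{-2}\Lambda^{2-5p/2}, & p>2.
	\end{cases}
\]
Note that $\kappa(d,\eps)\leq1+\Lambda$, and that $\kappa(d,\eps)=O(1)$ when $1/\eps\leq\poly(d)$.

\begin{theorem}\label{thm:sketch}
	Let $p\in[1,\infty)\setminus2\Z$. There are $C,\eps_0>0$ such that, for $0<\eps\leq\eps_0$, $d\geq C\Lambda$ and $n\geq Cn_p(d,\eps)$, an $\ell_p$-subspace sketch requires $\Omega(d\,n_p(d,\eps))$ bits, even for matrices with entries in $\{0,\pm1\}$.
\end{theorem}

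Our main result is the corresponding dimension bound.

\begin{theorem}\label{thm:dimension}
	Let $p\in[1,\infty)\setminus2\Z$. There are $C,\eps_0>0$ such that, for $0<\eps\leq\eps_0$ and $d\geq C\Lambda$,
	\[
		N_p(d,\eps)\gtrsim
		\begin{cases}
			\dfrac{d}{\eps^2\,\kappa(d,\eps)^{p+1/2}\log(2\kappa(d,\eps))}, & 1\leq p<2,\\[3ex]
			\dfrac{d^{p/2}}{\eps^2\log^{5p/2-1}(1/\eps)}, & p>2.
		\end{cases}
	\]
\end{theorem}

The second case solves the problem from \cite{Li26}. The first case, together with \eqref{eqn:linear}, gives the exact order whenever the accuracy is inverse polynomial.

\begin{corollary}\label{cor:exact}
	Let $1\leq p<2$ and $a>0$. If $d^{-a}\leq\eps\leq1/2$, then $N_p(d,\eps)\asymp_{p,a}d/\eps^2$.
\end{corollary}

For $p=1$, this says that in this range the $O(d/\eps^2)$ segments used in \cite{RR26} to approximate a zonotope are necessary, even if the new segments may have arbitrary directions.

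One might expect $N_p(d,\eps)\asymp d^\alpha/\eps^2$ for all $d\gtrsim\Lambda$. This is false for every $p$, so some loss in Theorem~\ref{thm:dimension} is unavoidable.

\begin{theorem}\label{thm:loss}
	Let $p\geq1$. For sufficiently small $\eps$ and $\Lambda\leq d\leq\Lambda^{3/2}$,
	\[
		N_p(d,\eps)\lesssim\frac{d\log d}{\eps^2}\left(\frac{d^2\log^3d}{\Lambda^3}\right)^{p}.
	\]
	In particular, for fixed $\beta<3/2$ and $\Lambda\leq d\leq\Lambda^\beta$, we have $N_p(d,\eps)=o(d/\eps^2)$ as $\eps\to0$.
\end{theorem}

Finally, we make the bounds for fixed $d$ uniform in $d$, which removes the assumption on the dimension.

\begin{theorem}\label{thm:all}
	Let $p\in[1,\infty)\setminus2\Z$. For all $d\geq2$ and $0<\eps\leq1/2$,
	\[
		\frac{d^\alpha\eps^{-2(d-1)/(d+2p)}}{\log^C(2/\eps)}
		\lesssim N_p(d,\eps)\lesssim
		d^\alpha\eps^{-2(d-1)/(d+2p)}\log^C(d/\eps).
	\]
\end{theorem}

We do not determine the exact logarithmic factor for $p>2$, nor for $p<2$ when $1/\eps$ is superpolynomial in $d$.

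\subsection{Review of the previous construction}

The instance of \cite{Li26} has $\widetilde\Theta(\eps^{-2})$ groups of rows, indexed by a Boolean cube of dimension $\Theta(\Lambda)$. About as many sign matrices, each of order $\Theta(d)$, are hidden in auxiliary coordinates. A derivative of the norm in these coordinates is estimated by polynomial fitting. It reveals the hidden matrices because the kernel $|\ip ij|^{p-2}$ on the cube has a large eigenvalue of high multiplicity. Thus a sketch needs $\widetilde\Omega(d^2/\eps^2)$ bits. An embedding into $\ell_p^N$ with rounded entries is a sketch of $O(Nd\log(d/\eps))$ bits, and the bound on $N$ follows.

This instance holds too few bits when $p>2$. Moreover, the eigenvalue estimate, the polynomial fitting and the rounding each lose logarithmic factors.

\subsection{Our modification}

We keep from \cite{Li26} the idea of reading hidden signs from a derivative. Our instance is a sign matrix with rows $(v_l\otimes w_i,\,z_{l,i})$, where the first half is fixed and the second half is uniformly random. The derivative of $\norm{A(x,y)}_p^p$ at $y=0$ is a known linear combination of the vectors $z_{l,i}$. From these combinations we recover most of the signs, that is, $\Theta(d)$ bits per row.

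For $p>2$, the tensor product supplies the missing rows. In dimension $T\asymp d/\Lambda$, about $T^{p/2}$ directions $v_l$ can be superposed while the norm stays bounded by a multiple of the Euclidean norm. A query along $v_l$ mainly sees the $\widetilde\Theta(\eps^{-2})$ rows with index $l$. Nearly orthogonal directions also underlie the $d^{p/2}$ sketching bound of \cite{LWW21}.

For $p<2$, we use one direction $v_1$ and give the $w_i$ dimension $\Theta(d)$. For polynomially many rows, the least eigenvalue of the kernel is then bounded below by a constant. One difference quotient suffices to estimate the derivative, because the higher-order terms have random signs and cancel. To avoid the last logarithm, we do not round the rows of the embedding but add Gaussian noise of constant relative size. This leaves $O(d)$ bits of information per row. The noise changes the norm by much more than $\eps$, but its mean effect is a known smoothing operator, and only the fluctuation has to be small. Randomized encodings play a similar role in the work of Alon and Klartag on Euclidean distances~\cite{AK17}.

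\section{Hard Instance}\label{sec:instance}

Write $\phi(t)=|t|^p$ and $\phi'(t)=p\sgn(t)|t|^{p-1}$, with $\sgn 0=0$. Let $C_0$ be a large absolute constant and assume $d\geq3C_0\Lambda$. Set
\[
	k=\begin{cases}\lfloor d/2\rfloor,&p<2,\\ \lceil C_0\Lambda\rceil,&p>2,\end{cases}
	\qquad T=\Bigl\lfloor\frac d{2k}\Bigr\rfloor,\qquad D=kT,\qquad \kappa=\kappa(k,\eps).
\]
Then $k\geq C_0\Lambda$ and $d/4\leq D\leq d/2$. If $p<2$, then $T=1$ and $\kappa\asymp\kappa(d,\eps)$. If $p>2$, then $\kappa\asymp\Lambda$. The hard matrix has $2D$ columns, and zero columns can be appended to reach $d$.

We shall choose small constants $c_1,c_2,c_3$ and $\eps_0$, in this order, depending only on $p$. Put
\[
	L=\lceil c_1T^\alpha\rceil,\qquad
	\eta=\begin{cases}c_2\kappa^{-1/2},&p<2,\\ c_2\kappa^{1/4-p/2},&p>2,\end{cases}\qquad
	m=\Bigl\lfloor\frac{c_3\eta^2\kappa^{1/2-p}k}{\eps^2}\Bigr\rfloor,\qquad n=Lm,
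\]
and $\sigma^2=\kappa^{1/2-p}k/m$. Since $\kappa\leq1+\Lambda$, for $\eps\leq\eps_0$ we have $n\asymp n_p(d,\eps)$ and
\begin{equation}\label{eqn:parameters}
	\eps/\eta\leq\sqrt{c_3}\,\sigma,\qquad k/\eta\leq m\leq k/\eps^2,\qquad\text{and}\quad m\geq k^p\ \text{ if }p>2.
\end{equation}
In particular, $m\geq k^\alpha$. The constants in Lemmata~\ref{lem:w}--\ref{lem:derivative} do not depend on $c_2$ or $c_3$.

\begin{lemma}\label{lem:w}
	There are $w_1,\dots,w_m\in\{-1,1\}^k$ such that $\frac1m\sum_i\phi(\ip{w_i}x)\leq C\norm x_2^p$ for all $x\in\R^k$, and such that the matrix
	\[
		M_{ii'}=\E\,\phi'(\ip{w_i}\theta)\,\phi'(\ip{w_{i'}}\theta),\qquad\theta\text{ uniform on }\Sph^{k-1},
	\]
	satisfies $M\succeq c\,\kappa^{1/2-p}I$.
\end{lemma}

\begin{lemma}\label{lem:v}
	If $c_1$ is small enough, there are $v_1,\dots,v_L\in\{-1,1\}^T$ such that $\frac1L\sum_l\phi(\ip{v_l}x)\leq C\norm x_2^p$ for all $x\in\R^T$, and such that the matrix $H_{ll'}=\frac1p\phi'(\ip{v_l}{v_{l'}}/T)$ satisfies $\norm{H-I}_F^2\leq L/100$.
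\end{lemma}

Fix these vectors. Let $Z$ be uniform in $\{-1,1\}^{n\times D}$, with rows $z_{l,i}$ indexed by $[L]\times[m]$. The hard matrix $A_Z$ has rows
\[
	(v_l\otimes w_i,\ z_{l,i})\in\{-1,1\}^D\times\{-1,1\}^D,
\]
and we write $f_Z(\xi)=\frac1n\norm{A_Z\xi}_p^p$ for $\xi\in\R^{2D}$.

\begin{lemma}\label{lem:good}
	There is a constant $K$ such that, with probability at least $0.99$, $f_Z(\xi)\leq K\norm\xi_2^p$ for all $\xi$.
\end{lemma}

We call $Z$ \emph{good} if this inequality holds.

\subsection{Analysis of Matrix \texorpdfstring{$M$}{M}}

Let $G$ be a standard Gaussian and $\He_j$ the monic Hermite polynomials. Differentiating the identity $\E\phi(\sqrt sG)=s^{p/2}\E\phi(G)$ $j$ times at $s=1$ gives
\[
	\E\,\phi(G)\He_{2j}(G)=p(p-2)\cdots(p-2j+2)\,\E\phi(G).
\]
Let $b_j$ be the square of this number divided by $(2j)!$. Since $p\notin2\Z$, every $b_j$ is positive, and
\[
	\frac{b_{j+1}}{b_j}=\frac{(2j-p)^2}{(2j+1)(2j+2)}=1-\frac{p+3/2}j+O(j^{-2}).
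\]
Hence $b_j\asymp(j+1)^{-p-3/2}$. For jointly Gaussian standard variables $G,G'$ with correlation $\rho$, the Hermite expansions of $\phi$ and $\phi'$ give
\begin{equation}\label{eqn:hermite}
	\E\,\phi(G)\phi(G')=\sum_{j\geq0}b_j\rho^{2j},\qquad
	\E\,\phi'(G)\phi'(G')=\sum_{j\geq1}2jb_j\rho^{2j-1}.
\end{equation}

We also need a norm estimate for a uniformly random $q\times r$ sign matrix $R$. Comparison with a Gaussian matrix and Chevet's inequality (see \cite{LT91}) give
\begin{equation}\label{eqn:chevet}
	\E\norm R_{2\to p}\lesssim q^{1/p}+q^{\max\{0,1/p-1/2\}}\sqrt r\lesssim(q+r^\alpha)^{1/p}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:w}]
	Choose the $w_i$ independently and uniformly, and let $\rho_{ii'}=\ip{w_i}{w_{i'}}/k$. The first property holds with probability $0.9$ by \eqref{eqn:chevet} and $m\geq k^\alpha$. By Hoeffding's inequality, with probability $0.9$ we have $\rho_{ii'}^2\leq C\log(2m)/k$ for all $i\neq i'$. Fix a choice with both properties.

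	Put $\lambda=\log(k/\Lambda)\geq\log C_0$. By \eqref{eqn:parameters}, $\log(2m)\leq\lambda+4\Lambda\leq5\lambda\Lambda$. Thus $\rho_{ii'}^2\leq5C\lambda e^{-\lambda}\leq e^{-\lambda/2}$ when $C_0$ is large. It follows that $|\rho_{ii'}|^r\leq1/(2m)$ for $i\ne i'$ and $r\geq16\kappa$. The matrix $(\rho_{ii'}^r)$ is a Gram matrix for every $r$, and by diagonal dominance it is $\succeq I/2$ for $r\geq16\kappa$.

	Let $g$ be a standard Gaussian vector in $\R^k$. Apply \eqref{eqn:hermite} to $\ip{w_i}g/\sqrt k$ and $\ip{w_{i'}}g/\sqrt k$, and use the homogeneity of $\phi'$:
	\[
		\E\bigl(\norm g_2/\sqrt k\bigr)^{2p-2}\cdot M=\sum_{j\geq1}2jb_j\,(\rho_{ii'}^{2j-1})_{i,i'}\succeq\sum_{j\geq16\kappa}jb_j\,I\succeq c\,\kappa^{1/2-p}I.
	\]
	The scalar on the left is at most a constant.
\end{proof}

\subsection{Good Sign Matrices}

\begin{proof}[Proof of Lemma~\ref{lem:v}]
	If $p<2$, then $T=L=1$ and we take $v_1=1$. If $p>2$, choose the $v_l$ independently and uniformly. The diagonal of $H$ equals $1$, and Khintchine's inequality gives
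	\[
		\E\norm{H-I}_F^2\leq C_pL(L-1)T^{1-p}\leq C_pc_1LT^{1-p/2}\leq C_pc_1L.
	\]
	So the second property holds with probability $0.9$ when $c_1$ is small. The first holds with probability $0.9$ by \eqref{eqn:chevet}, since $L\geq c_1T^\alpha$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:good}]
	Identify $x\in\R^D$ with a $T\times k$ matrix $X$, and let $g$ be a standard Gaussian vector in $\R^T$. By Lemma~\ref{lem:v} and then Lemma~\ref{lem:w},
	\[
		\frac1n\sum_{l,i}|v_l^\top Xw_i|^p\lesssim\frac1m\sum_i\norm{Xw_i}_2^p\asymp\E\,\frac1m\sum_i|\ip{X^\top g}{w_i}|^p\lesssim\E\norm{X^\top g}_2^p\lesssim\norm X_F^p.
	\]
	Since $n\geq c_1D^\alpha$, \eqref{eqn:chevet} gives $\norm Z_{2\to p}^p\lesssim n$ with probability $0.99$. The triangle inequality completes the proof.
\end{proof}

\section{Recovery of the Sign Matrix}

Let $\cN$ be a $(1/2)$-net of $\Sph^{D-1}$ with $|\cN|\leq5^D$. A \emph{query} is a triple $(l,\theta,y)\in[L]\times\Sph^{k-1}\times\cN$. It determines the unit vector $x=T^{-1/2}v_l\otimes\theta$. For a function $f$ on $\R^{2D}$ and a function $F$ on queries, define
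\[
	\Delta f(l,\theta,y)=\frac{f(x,\eta y)-f(x,-\eta y)}{2\eta},\qquad
	\norm F_*^2=\E_{l,\theta}\max_{y\in\cN}F(l,\theta,y)^2,
\]
where $l$ and $\theta$ are uniform. If $F$ is random, bounding the maximum by an $\ell_D$-norm gives
\begin{equation}\label{eqn:net}
	\E\norm F_*^2\leq25\,\E_{l,\theta}\max_{y\in\cN}\norm{F(l,\theta,y)}_{L^D}^2,
\end{equation}
where $\norm X_{L^q}=(\E|X|^q)^{1/q}$ refers to the randomness of $F$.

Given a query and a row index $a=(l',i)$, write
\[
	t_a=\ip{v_{l'}\otimes w_i}x=\sqrt T\,\frac{\ip{v_l}{v_{l'}}}T\ip{w_i}\theta,\qquad s_a=\ip{z_a}y.
\]
The quotient $\Delta f_Z$ should be close to $\frac1n\sum_a\phi'(t_a)s_a$. To describe this sum, define for $Y\in\R^{n\times D}$ with rows $Y_{l,i}$
\[
	\Psi Y(l,\theta,y)=\frac{T^{(p-1)/2}}n\sum_{i=1}^m\phi'(\ip{w_i}\theta)\ip{Y_{l,i}}y.
\]
By the homogeneity of $\phi'$,
\begin{equation}\label{eqn:linear_term}
	\frac1n\sum_a\phi'(t_a)s_a=\Psi\bar Z,\qquad\text{where}\quad\bar Z=(H\otimes I_m)Z.
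\end{equation}

\begin{lemma}\label{lem:injective}
	There is a constant $c_*>0$ such that $\norm{\Psi Y}_*\geq c_*\sigma\norm Y_F/\sqrt{nD}$ for all $Y$.
\end{lemma}
\begin{proof}
	Let $Y_l$ be the $m\times D$ block of $Y$ with index $l$. Since $\max_{y\in\cN}|\ip uy|\geq\norm u_2/2$ for every $u$, Lemma~\ref{lem:w} gives
	\[
		\norm{\Psi Y}_*^2\geq\frac{T^{p-1}}{4n^2L}\sum_l\tr(Y_l^\top MY_l)\gtrsim\frac{T^{p-1}\kappa^{1/2-p}}{n^2L}\norm Y_F^2=\frac{T^p}{L^2}\,\sigma^2\,\frac{\norm Y_F^2}{nD}.
	\]
	Finally, $L^2\leq4T^p$ in both ranges of $p$.
\end{proof}

The dimension bound for $p<2$ requires recovery from a smoothed norm. With $g$ a standard Gaussian vector in $\R^{2D}$, let
\[
	S_\delta f(\xi)=\E f\bigl(\xi+\delta\norm\xi_2\,g/\sqrt{2D}\bigr).
\]
If $f=\phi(\ip u\cdot)$ and $\norm u_2=\sqrt{2D}$, then
\begin{equation}\label{eqn:smoothing}
	S_\delta f(\xi)=\E\,\phi(\ip u\xi+\delta\norm\xi_2G)=\E\,\phi(\ip{u+\delta g}\xi).
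\end{equation}
Every row of $A_Z$ has this length. We call $\delta$ \emph{admissible} if $\delta=0$, or if $p<2$ and $0<\delta\leq\eta$.

\begin{lemma}\label{lem:derivative}
	For admissible $\delta$, $\ \E_Z\norm{\Delta S_\delta f_Z-\Psi\bar Z}_*^2\leq Cc_2\sigma^2$.
\end{lemma}

The proof is in Section~\ref{sec:derivative}. Using Markov's inequality, we now fix $c_2$ so that
\begin{equation}\label{eqn:c2}
	\Pr\bigl\{\norm{\Delta S_\delta f_Z-\Psi\bar Z}_*\leq c_*\sigma/40\bigr\}\geq0.99
\end{equation}
for every admissible $\delta$. Below, $I(\cdot\,;\cdot)$ denotes mutual information; see \cite{CT06} for its standard properties.

\begin{lemma}\label{lem:recovery}
	Let $\delta$ be admissible, and let $W$ be a random variable that determines a function $\tilde f$ on $\R^{2D}$. If $\norm{\Delta(\tilde f-S_\delta f_Z)}_*\leq c_*\sigma/40$ with probability at least $0.85$, then $I(Z;W)\gtrsim nD$.
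\end{lemma}
\begin{proof}
	From $W$, compute a matrix $\widehat Y$ that minimizes $\norm{\Delta\tilde f-\Psi Y}_*$. By \eqref{eqn:c2}, with probability at least $0.84$ we have $\norm{\Delta\tilde f-\Psi\bar Z}_*\leq c_*\sigma/20$. On this event $\norm{\Psi(\widehat Y-\bar Z)}_*\leq c_*\sigma/10$, so $\norm{\widehat Y-\bar Z}_F^2\leq nD/100$ by Lemma~\ref{lem:injective}. Also, by Lemma~\ref{lem:v},
	\[
		\E\norm{\bar Z-Z}_F^2=\norm{H-I}_F^2\,mD\leq nD/100.
	\]
	Round the entries of $\widehat Y$ to signs. The number of errors is at most $2\norm{\widehat Y-\bar Z}_F^2+2\norm{\bar Z-Z}_F^2$, so the expected fraction of errors is at most $0.16+0.04=0.2$. The entries of $Z$ are independent uniform bits. Fano's inequality for each entry and the concavity of the binary entropy $h_2$ give $I(Z;W)\geq(1-h_2(0.2))nD$ bits.
\end{proof}

It remains to fix $c_3$. By \eqref{eqn:parameters}, for admissible $\delta$ and any function $h$,
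\begin{equation}\label{eqn:c3}
	|h(\xi)|\leq C'\eps\norm\xi_2^p\ \text{ for all }\xi
	\quad\Longrightarrow\quad
	\norm{\Delta S_\delta h}_*\leq CC'\eps/\eta\leq CC'\sqrt{c_3}\,\sigma.
\end{equation}
We use this three times below, with $C'$ depending only on $p$ and $K$. We take $c_3$ so small that the right-hand side is at most $c_*\sigma/80$ each time.

\subsection{Approximation of Derivative}\label{sec:derivative}

We use the following form of Bernstein's inequality \cite[Chapter 2]{BLM13}. If $X_a$ are independent and centered, and $\E|X_a|^j\leq j!\,\nu_ab^{j-2}$ for all integers $j\geq2$, then for $q\geq2$,
\begin{equation}\label{eqn:bernstein}
	\Bigl\|\sum_aX_a\Bigr\|_{L^q}^2\lesssim q\sum_a\nu_a+q^2b^2.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:derivative}]
	Fix a query. By \eqref{eqn:linear_term} and \eqref{eqn:smoothing}, $\Delta S_\delta f_Z-\Psi\bar Z=\frac1n\sum_aX_a$, where
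	\[
		X_a=s_a\,\E_h\bigl[\phi'(t_a+h)-\phi'(t_a)\bigr],\qquad h=\eta s_aU+\delta\sqrt{1+\eta^2}\,G,
	\]
	and $U$ is uniform on $[-1,1]$ and independent of $G$. Each $X_a$ is an odd function of $s_a$, so the $X_a$ are independent and centered. Khintchine's inequality gives $\E|s_a|^q\leq q^{q/2}$ for $q\geq2$.

	Suppose first that $p<2$, so that $D=k$ and $n=m$. For $t\neq0$,
	\[
		|\phi'(t+h)+\phi'(t-h)-2\phi'(t)|\lesssim|h|^{p-1}\min\{1,|h/t|\}.
	\]
	Indeed, if $|h|\geq|t|/2$, each term on the left is $O(|h|^{p-1})$. Otherwise, the left side is $O(h^2|t|^{p-3})$, and $3-p\geq1$. Since $h$ is symmetric and $\delta\leq\eta$, we obtain
	\[
		|X_a|\lesssim\eta^{p-1}(1+|s_a|)^p\min\{1,\eta(1+|s_a|)/|t_a|\}.
	\]
	For $j\geq2$, it follows that
	\[
		\E|X_a|^j\leq(C\eta^{p-1})^j\,\E(1+|s_a|)^{2j+2}\min\{1,\eta^2/t_a^2\}.
	\]
	So \eqref{eqn:bernstein} applies with $\nu_a=C\eta^{2p-2}\min\{1,\eta^2/t_a^2\}$ and $b=C\eta^{p-1}$. As a function of $\theta$, the variable $t_a$ has a density bounded by an absolute constant, whence $\E_\theta\nu_a\lesssim\eta^{2p-1}$. By \eqref{eqn:net} and $k/m\leq\eta$, the expectation in the lemma is at most a constant times
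	\[
		\eta^{2p-1}\frac km+\eta^{2p-2}\frac{k^2}{m^2}\leq2\eta^{2p-1}\frac km=2c_2^{2p-1}\sigma^2\leq2c_2\sigma^2.
	\]

	Now let $p>2$, so that $\delta=0$. The mean value theorem gives
	\[
		|X_a|\lesssim\eta s_a^2\bigl(|t_a|^{p-2}+|s_a|^{p-2}\bigr).
	\]
	We have $|t_a|,|s_a|\leq\sqrt D$. In $|X_a|^j$, bound $j-2$ of the factors in parentheses by $2D^{p/2-1}$. This shows that \eqref{eqn:bernstein} applies with $\nu_a=C\eta^2(1+|t_a|^{2p-2})$ and $b=C\eta D^{p/2-1}$. Since $\norm H_F^2\leq2L$,
	\[
		\E_{l,\theta}\,\frac1n\sum_a|t_a|^{2p-2}=T^{p-1}\frac{\norm H_F^2}{L^2}\,\E_\theta|\ip{w_1}\theta|^{2p-2}\lesssim T^{p/2-1}.
	\]
	Recall that $n\asymp T^{p/2}m$ and $m\geq k^p$. By \eqref{eqn:net}, the expectation in the lemma is at most a constant times
	\[
		\eta^2\Bigl(\frac{T^{p/2-1}D}n+\frac{D^p}{n^2}\Bigr)\lesssim\eta^2\Bigl(\frac km+\frac{k^p}{m^2}\Bigr)\leq2\eta^2\frac km=2c_2^2\sigma^2.\qedhere
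	\]
\end{proof}

\subsection{Lower Bound for Subspace Sketches}

\begin{proof}[Proof of Theorem~\ref{thm:sketch}]
	Run the sketch on $A_Z$, padded with zero rows and columns. Let $W$ consist of the stored bits and the random coins, and let $\tilde f=Q_p/n$. With probability at least $0.89$, the sketch is correct and $Z$ is good. In that case $|\tilde f(\xi)-f_Z(\xi)|\leq K\eps\norm\xi_2^p$ for all $\xi$. By \eqref{eqn:c3} and Lemma~\ref{lem:recovery} with $\delta=0$, we get $I(Z;W)\gtrsim nD\asymp d\,n_p(d,\eps)$. The coins are independent of $Z$, so $I(Z;W)$ is at most the number of stored bits.
\end{proof}

\section{Dimension Lower Bound}

In this section we prove Theorem~\ref{thm:dimension}. Let $N=N_p(d,\eps)$, and note that $N\geq d\geq2D$. For each good $Z$, choose an embedding $\Phi$ for $A_Z$ and put $B_Z=n^{-1/p}\Phi A_Z\in\R^{N\times2D}$. Then
\begin{equation}\label{eqn:B}
	\norm{B_Z}_{2\to p}\leq C,\qquad\bigl|\norm{B_Z\xi}_p^p-f_Z(\xi)\bigr|\leq C\eps\norm\xi_2^p\quad\text{for all }\xi.
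\end{equation}
If $Z$ is not good, put $B_Z=0$.

\subsection{The Case \texorpdfstring{$p>2$}{p>2}}

The matrices with $\norm B_{2\to p}\leq C$ form a ball in a normed space of dimension $2ND$. This ball has an $\eps$-net, in the same norm, of size at most $(1+2C/\eps)^{2ND}$. Let $W$ be a net point nearest to $B_Z$, and let $\tilde f(\xi)=\norm{W\xi}_p^p$. For good $Z$, we have $|\tilde f(\xi)-f_Z(\xi)|\leq C'\eps\norm\xi_2^p$. By \eqref{eqn:c3} and Lemma~\ref{lem:recovery} with $\delta=0$,
\[
	nD\lesssim I(Z;W)\lesssim ND\Lambda.
\]
Hence $N\gtrsim n_p(d,\eps)/\Lambda$, as claimed.

\subsection{The Case \texorpdfstring{$1\leq p<2$}{1<=p<2}}

We may assume $N\leq n$, since otherwise there is nothing to prove.

First we balance the rows. Write $\norm{B_Z\xi}_p^p=\sum_j\omega_j\phi(\ip{u_j}\xi)$ with $\omega_j\geq0$ and $\norm{u_j}_2=\sqrt{2D}$. Averaging over $\xi\in\Sph^{2D-1}$ and using \eqref{eqn:B} shows that $\sum_j\omega_j\leq K_1$ for a constant $K_1$. Split the $j$-th term into $\lceil N\omega_j/K_1\rceil$ equal terms, and add terms of weight zero, to obtain exactly $2N$ terms of weight at most $K_1/N$. Then round each weight down to a multiple of $\eps/(ND)$. As $\phi(\ip{u_j}\xi)\leq2D\norm\xi_2^p$, this changes the sum by at most $4\eps\norm\xi_2^p$. Keeping the same notation, we arrive at
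\[
	\hat f(\xi)=\sum_{j=1}^{2N}\omega_j\phi(\ip{u_j}\xi)\leq C\norm\xi_2^p,\qquad0\leq\omega_j\leq K_1/N.
\]
For good $Z$, $|\hat f(\xi)-f_Z(\xi)|\leq C'\eps\norm\xi_2^p$. So \eqref{eqn:c3} gives, for admissible $\delta$,
\begin{equation}\label{eqn:bias}
	\norm{\Delta S_\delta(\hat f-f_Z)}_*\leq c_*\sigma/80.
\end{equation}

Next we add noise. For a small constant $c_4$, let
\[
	\delta^2=c_4\eta^2\sigma^2N/D=c_4\eta^2\kappa^{1/2-p}N/n,
\]
which is admissible. Let $g_1,\dots,g_{2N}$ be standard Gaussian vectors in $\R^{2D}$, independent of each other and of $Z$. Define
\[
	\tilde u_j=u_j+\delta g_j,\qquad W=(\omega_j,\tilde u_j)_{j\leq2N},\qquad\tilde f(\xi)=\sum_j\omega_j\phi(\ip{\tilde u_j}\xi).
\]
By \eqref{eqn:smoothing}, the expectation of $\tilde f$ given $Z$ is $S_\delta\hat f$.

To bound the fluctuation, fix $Z$ and $\xi$ with $\norm\xi_2\leq2$. Then $\tilde f(\xi)$ equals
\[
	F(G_1,\dots,G_{2N})=\sum_j\omega_j\phi(\ip{u_j}\xi+\delta\norm\xi_2G_j),
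\]
where the $G_j$ are independent standard Gaussians. Since $2p-2\leq p\leq2$,
\[
	\norm{\nabla F}_2^2\lesssim\delta^2\sum_j\omega_j^2\bigl(1+\phi(\ip{u_j}\xi)+G_j^2\bigr)\lesssim\frac{\delta^2}N\Bigl(1+\frac1N\sum_jG_j^2\Bigr).
\]
Pisier's inequality \cite{Pisier86} states that $\norm{F-\E F}_{L^q}\lesssim\sqrt q\,\bigl\|\norm{\nabla F}_2\bigr\|_{L^q}$ for locally Lipschitz $F$ and $q\geq2$. Taking $q=D\leq N$, we get $\norm{\tilde f(\xi)-S_\delta\hat f(\xi)}_{L^D}\lesssim\delta\sqrt{D/N}$. By \eqref{eqn:net},
\[
	\E\norm{\Delta(\tilde f-S_\delta\hat f)}_*^2\lesssim\frac{\delta^2D}{\eta^2N}=c_4\sigma^2.
\]
For small $c_4$, this norm is at most $c_*\sigma/80$ with probability $0.99$. Together with \eqref{eqn:bias}, Lemma~\ref{lem:recovery} yields $I(Z;W)\gtrsim nD$.

Finally, we bound the information from above. Each weight takes at most $1+K_1D/\eps$ values and $D\gtrsim\Lambda$, so the vector $\omega$ has entropy $O(ND)$. Given $\omega$, the vectors $u_j$ have $4ND$ coordinates in total, of mean square $1$, and each coordinate is observed with independent $N(0,\delta^2)$ noise. The capacity bound for the Gaussian channel gives $I(u;\tilde u\mid\omega)\leq2ND\log(1+\delta^{-2})$. Since $\delta^{-2}\asymp\kappa^{p+1/2}n/N$, the data processing inequality yields
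\[
	nD\lesssim I(Z;W)\lesssim ND\bigl(\log(2\kappa)+\log(n/N)\bigr).
\]
This forces $n/N\lesssim\log(2\kappa)$, and completes the proof of Theorem~\ref{thm:dimension}.\qed

\begin{proof}[Proof of Corollary~\ref{cor:exact}]
	The upper bound is \eqref{eqn:linear}. If $\eps$ is small in terms of $p$ and $a$, then $d\geq e^{\Lambda/a}$ gives $d\geq C\Lambda$ and $\kappa(d,\eps)\leq1+2a$, and Theorem~\ref{thm:dimension} applies. Otherwise the bound $N_p(d,\eps)\geq d$ suffices.
\end{proof}

\section{Small Dimensions}

We now prove Theorems~\ref{thm:loss} and~\ref{thm:all}. The parameters of Section~\ref{sec:instance} are no longer in use. The point of the next lemma is that the dependence on $d$ is polynomial; for fixed $d$, see \cite{BLM89,Mat96,LLW23,Li26a}.

\begin{lemma}\label{lem:small}
	Let $p\in[1,\infty)\setminus2\Z$. For all $d\geq2$ and $0<\eps\leq1/2$,
	\[
		d^{-p-1/2}\eps^{-2(d-1)/(d+2p)}\lesssim N_p(d,\eps)\lesssim d^C\eps^{-2(d-1)/(d+2p)}\log(2/\eps).
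	\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
	If $\eps>\eps_0$, use \eqref{eqn:classical} and the bound $N_p(d,1/2)\gtrsim d^\alpha$ \cite{BDGJN77}. Let $\eps\leq\eps_0$. If $d\leq C\Lambda$, powers of $d$ are bounded by powers of $\Lambda$, and Lemma~\ref{lem:small} applies. If $d\geq C\Lambda$, then $\eps^{-2(d-1)/(d+2p)}\asymp\eps^{-2}$, and we use Theorem~\ref{thm:dimension} and \eqref{eqn:classical}.
\end{proof}

\subsection{Lower Bound}

\begin{proof}[Proof of the lower bound in Lemma~\ref{lem:small}]
	Let $\mu_0$ be the uniform probability measure on $\Sph^{d-1}$, and let $N=N_p(d,\eps)$. Discretize $\mu_0$, apply an embedding, and normalize the total mass. This gives a probability measure $\nu$ on $\Sph^{d-1}$ with at most $N$ atoms such that
	\[
		\int\phi(\ip ux)\,d\nu(u)=(1+O(\eps))\int\phi(\ip ux)\,d\mu_0(u)\qquad\text{for all }x.
	\]
	Take the mean square of the difference over a standard Gaussian vector $x$. By \eqref{eqn:hermite},
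	\[
		\eps^2\gtrsim\sum_{j\geq0}b_j\,\Bigl\|\int u^{\otimes2j}\,d(\nu-\mu_0)\Bigr\|_2^2
		=\sum_{j\geq0}b_j\Bigl(\iint\ip uv^{2j}\,d\nu\,d\nu-\beta_j\Bigr),
	\]
	where
	\[
		\beta_j=\int u_1^{2j}\,d\mu_0=\prod_{i=0}^{j-1}\Bigl(1-\frac{d-1}{d+2i}\Bigr)\leq\Bigl(1+\frac{2j}d\Bigr)^{-(d-1)/2}.
	\]
	Every summand is nonnegative. The double integral is at least $1/N$ because of its diagonal terms, while $\beta_j\leq1/(2N)$ for $j\geq d(2N)^{2/(d-1)}$. Summing over these $j$ gives
	\[
		\eps^2\gtrsim N^{-1}\bigl(dN^{2/(d-1)}\bigr)^{-p-1/2}=d^{-p-1/2}N^{-(d+2p)/(d-1)}.\qedhere
	\]
\end{proof}

\subsection{From Approximation to Embedding}

For upper bounds, it suffices to treat matrices $A$ of rank $d$. By Lewis's theorem \cite{Lewis78}, after a change of basis,
\[
	\norm{Ax}_p^p=\int\phi(\ip ux)\,d\mu(u),\qquad\int uu^\top d\mu(u)=I,
\]
where $\mu$ is a probability measure whose atoms are the nonzero rows of $A$ rescaled to length $\sqrt d$. Reweighting $\mu$ amounts to selecting and rescaling rows. Let $\cK=\{x:\norm{Ax}_p\leq1\}$. For $x\in\cK$, we have $\int|\ip ux|\,d\mu\leq1$, so $\norm x_2^2=\int\ip ux^2d\mu\leq\sqrt d\norm x_2$. Thus $\norm x_2\leq\sqrt d$.

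We say that $\cK$ is \emph{$(R,\tau)$-approximable} if, for every finite $U\subset\sqrt d\,\Sph^{d-1}$, there is a subspace $V\subseteq\R^U$ of dimension at most $R$ such that
\[
	\min_{v\in V}\frac1{|U|}\sum_{u\in U}\bigl(\phi(\ip ux)-v(u)\bigr)^2\leq\tau^2\qquad\text{for all }x\in\cK.
\]

\begin{lemma}\label{lem:coloring}
	If $\cK$ is $(R,\tau)$-approximable with $R\geq1$, then $A$ has an embedding with error $\eps$ and $O(R+\eps^{-2}\tau^2d\log(d+1/\tau))$ rows.
\end{lemma}
\begin{proof}
	We use the partial coloring theorem of Lovett and Meka \cite{LM15}. If $a_j\in\R^q$ and $\lambda_j\geq0$ satisfy $\sum_je^{-\lambda_j^2/16}\leq q/16$, then some $\chi\in[-1,1]^q$, with at least $q/2$ coordinates equal to $\pm1$, satisfies $|\ip\chi{a_j}|\leq\lambda_j\norm{a_j}_2$ for all $j$. This exact form, with countably many constraints allowed, follows from theirs by compactness.

	Consider a probability measure with $q'\geq CR$ atoms. Let $u_1,\dots,u_q$ be the $q=\lfloor q'/2\rfloor$ lightest ones. Their weights satisfy $\omega_i\leq1/q$. Take $V$ for this set, and let $V'\subseteq\R^q$ be spanned by $\omega$ and the vectors $(\omega_iv(u_i))_i$ with $v\in V$. Let $r(x)$ be the projection of $(\omega_i\phi(\ip{u_i}x))_i$ onto the orthogonal complement of $V'$. For $x,x'\in\cK$,
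	\[
		\norm{r(x)}_2\leq\tau/\sqrt q,\qquad\norm{r(x)-r(x')}_2\leq p\,d^{p-1/2}\norm{x-x'}_2/\sqrt q.
	\]
	Hence $r(\cK)$ has $(2^{-j}\tau/\sqrt q)$-nets $\cR_j$ with $\cR_0=\{0\}$ and $|\cR_j|\leq(1+2^{j+1}pd^p/\tau)^d$.

	Apply the theorem with threshold $0$ for a basis of $V'$. For $j\geq1$, use threshold $4\sqrt{\log(2^j|\cR_j|)}$ for the difference between each point of $\cR_j$ and a nearest point of $\cR_{j-1}$. The sum in the hypothesis is at most $R+2\leq q/16$. We obtain $\chi\perp V'$ such that, summing along chains,
	\[
		\sup_{x\in\cK}\Bigl|\sum_i\chi_i\omega_i\phi(\ip{u_i}x)\Bigr|=\sup_{x\in\cK}|\ip\chi{r(x)}|\lesssim\tau\sqrt{d\log(d+1/\tau)/q}.
	\]
	After replacing $\chi$ by $-\chi$ if necessary, at least $q/4$ coordinates equal $-1$. The new weights $(1+\chi_i)\omega_i$ preserve the total mass and remove a constant fraction of the atoms.

	Start from $\mu$ and repeat until the stated number of atoms is reached. The errors are dominated by a geometric series, and their sum is at most $\eps$ on $\cK$. Homogeneity turns this into a relative error.
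\end{proof}

\subsection{Piecewise Polynomial Approximation}

The following argument uses a partition with few crossings, as Matou\v sek \cite{Mat96} did for zonotopes in fixed dimension.

\begin{proof}[Proof of the upper bound in Lemma~\ref{lem:small}]
	We show that $\cK$ is $(d^C\gamma^{-(d-1)},\,d^C\gamma^{p+1/2})$-approximable for every $\gamma\in(0,1)$. Lemma~\ref{lem:coloring} with $\gamma=\eps^{2/(d+2p)}$ then gives the result.

	Divide each $u\in U$ by its coordinate of largest modulus, divide $x$ by $\sqrt d$, and split $U$ into $d$ classes. At the cost of a factor $d$ in $R$ and $d^p$ in $\tau$, we may thus assume that $U\subset\{1\}\times[-1,1]^{d-1}$ and $\norm x_2\leq1$. Put $\rho=8ed\gamma$, $r=\lceil p\rceil+1$ and $\vartheta(t)=\arctan(t/\rho)$.

	For each $t_0\in\R$ there is a polynomial $P_{t_0}$ of degree at most $r$ such that, for $|t-t_0|\leq\rho$,
	\begin{equation}\label{eqn:local}
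		|\phi(t)-P_{t_0}(t)|\lesssim\rho^p\,\frac{\rho|t-t_0|}{\rho^2+t_0^2}\asymp\rho^p|\vartheta(t)-\vartheta(t_0)|.
	\end{equation}
	If $|t_0|\leq2\rho$, take the constant $\phi(t_0)$. Otherwise take the Taylor polynomial. Its error is $O(|t_0|^{p-r-1}\rho^r|t-t_0|)$, which suffices because $r+1-p\geq2$.

	Let $\lambda$ be a finitely supported probability measure on the unit ball. On the disjoint union of its support and $[d]$, define
	\[
		F_u(x)=\tfrac12+\tfrac14\vartheta(\ip ux),\qquad F_u(j)=\tfrac12(1+u_j).
	\]
	These $[0,1]$-valued functions are obtained by pointwise increasing maps from an affine space of dimension $d-1$, so their pseudo-dimension is at most $d-1$. By Haussler's theorem \cite{Hau95}, such a class has a $t$-net of size at most $ed(2e/t)^{d-1}$ in $L^1$ of any probability measure. Use $t=2e\gamma$ and the average of $\lambda$ and the uniform measure on $[d]$. This partitions $U$ into at most $ed\gamma^{-(d-1)}$ cells, each with a center $c$, such that every $u$ in the cell satisfies
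	\[
		\norm{u-c}_1\leq\rho,\qquad\int|\vartheta(\ip ux)-\vartheta(\ip cx)|\,d\lambda(x)\leq\rho.
	\]
	The first inequality gives $|\ip{u-c}x|\leq\rho$, so the integrand is at most $1$. By \eqref{eqn:local},
	\[
		\int\bigl(\phi(\ip ux)-P_{\ip cx}(\ip ux)\bigr)^2d\lambda(x)\lesssim\rho^{2p+1}.
	\]
	The approximants are polynomials in $u$ of degree at most $r$ on each cell. They lie in a space of dimension $R'\leq d^C\gamma^{-(d-1)}$.

	It remains to pass from averages to all $x$. Give $\R^U$ the normalized inner product and let $z_x=(\phi(\ip ux))_{u\in U}$. We have found, for each $\lambda$, a matrix $Q$ with $0\preceq Q\preceq I$ and $\tr Q\leq R'$, namely an orthogonal projection, such that $\int\ip{z_x}{(I-Q)z_x}\,d\lambda\lesssim\rho^{2p+1}$. These matrices form a compact convex set. By the minimax theorem, a single $Q$ satisfies $\ip{z_x}{(I-Q)z_x}\lesssim\rho^{2p+1}$ for all $x$. Let $V$ be spanned by its eigenvectors with eigenvalue at least $1/2$. Then $\dim V\leq2R'$, and the squared distance from $z_x$ to $V$ is at most $2\ip{z_x}{(I-Q)z_x}$.
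\end{proof}

\subsection{Necessity of a Logarithmic Loss}

\begin{proof}[Proof of Theorem~\ref{thm:loss}]
	Let $k$ be an integer with $p+1<k\leq d$. We show that $\cK$ is $(d^{Ck},\,C(d/k^{3/2})^p)$-approximable.

	We first cover $\cK$ by Maurey's empirical method. Sample $u_1,\dots,u_q$ independently from $\mu$, where $q=100d^3$. Then $\E\norm{\frac1q\sum_ju_ju_j^\top-I}_F^2\leq d^2/q$. By symmetrization and the contraction principle \cite{LT91},
	\[
		\E\sup_{x\in\cK}\frac1q\sum_j|\ip{u_j}x|\leq1+2\sqrt d\sqrt{d/q}\leq2.
	\]
	So for some sample, every $x\in\cK$ is within distance $1$ of $\frac1q\sum_j\ip{u_j}xu_j$, and this point lies in the convex hull of the vectors $\pm4u_j$. Every point of the hull is within $4\sqrt{d/k}$ of an average of $k$ of these vectors, as one sees by sampling them independently. Thus $\cK$ is covered by $(2q)^k$ Euclidean balls of radius $5\sqrt{d/k}$.

	The derivative $\phi^{(\lceil p\rceil-1)}$ is H\"older continuous on all of $\R$, with exponent $p-\lceil p\rceil+1$. By Jackson's theorem \cite{DL93}, for every $a\in\R$ there is therefore a polynomial $P_a(s)=\sum_{j\leq k}c_j(a)s^j$ with
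	\[
		|\phi(a+s)-P_a(s)|\lesssim(d/k^{3/2})^p\qquad\text{for }|s|\leq5d/\sqrt k,
	\]
	with a constant independent of $a$. If $x$ lies in the ball with center $x_0$, then $P_{\ip u{x_0}}(\ip u{x-x_0})$ approximates $\phi(\ip ux)$ with this error for all $u\in\sqrt d\,\Sph^{d-1}$. As a function of $u$, it lies in the span of the functions $c_j(\ip u{x_0})\,\pi(u)$, where $\pi$ is a monomial of degree $j\leq k$. Over all centers, there are at most $(2q)^k(d+1)^k\leq d^{Ck}$ such functions, which proves the claim.

	Lemma~\ref{lem:coloring} now gives
	\[
		N_p(d,\eps)\lesssim d^{Ck}+\frac{d\log d}{\eps^2}\Bigl(\frac{d^2}{k^3}\Bigr)^p.
	\]
	Take $k=\lfloor\Lambda/(C\log d)\rfloor$. For $\Lambda\leq d\leq\Lambda^{3/2}$ and small $\eps$, this satisfies $p+1<k\leq d$. The first term is at most $1/\eps$ and is dominated by the second.
\end{proof}

\end{document}
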